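\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,dsfont}
\usepackage[margin=1.15in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathbf{V}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\mm}{\|\mathbf{m}\|}
\newcommand{\les}{\lesssim}
\newcommand{\ind}[1]{\mathds{1}_{#1}}
\numberwithin{equation}{section}

\begin{document}

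\title[Multiple ergodic averages along the primes]{Polynomial multiple ergodic averages along the primes: commuting transformations and repeated degrees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $T_0,\ldots,T_k$ be commuting measure-preserving transformations, let $P_0,\ldots,P_k$ be nonconstant integer polynomials of distinct degrees, and let $\La$ be the von Mangoldt function. We prove that the averages
\[
\frac1N\sum_{n\le N}\La(n)\prod_{i=1}^k f_i(T_i^{P_i(n)}x)
\]
and
\[
\frac1N\sum_{n\le N}\La(n)f_0(T_0^{P_0(n)}x)\prod_{i=1}^k f_i(T_0^{P_0(n)}T_i^{P_i(n)}x)
\]
converge almost everywhere and satisfy $r$-variational inequalities over all $N$, for every $r>2$. The first result extends a theorem of Mirek, Wan and Wright from one transformation to commuting transformations, and from lacunary scales to all scales. The second allows the iterates to have equal degrees; for example, it covers $p^k,p^k+p,\ldots,p^k+p^{k-1}$ for every $k$. The case of arbitrary polynomials is not settled here.
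\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and statement of the main results}
By a \emph{system} we mean a $\sigma$-finite measure space $(X,\nu)$ with commuting invertible measure-preserving transformations $T_0,\ldots,T_k$. For polynomials $P_0,\ldots,P_k\in\Z[n]$, a weight $w:\Z_+\to\mathbb C$ and a real number $N\ge1$, put
\begin{align}
A_{N,w}(f_1,\ldots,f_k)(x)&:=\frac1N\sum_{1\le n\le N}w(n)\prod_{i=1}^k f_i(T_i^{P_i(n)}x),\label{defA}\\
B_{N,w}(f_0,\ldots,f_k)(x)&:=\frac1N\sum_{1\le n\le N}w(n)f_0(T_0^{P_0(n)}x)\prod_{i=1}^k f_i(T_0^{P_0(n)}T_i^{P_i(n)}x).\label{defB}
\end{align}
In \eqref{defB} the whole configuration is carried along the orbit $T_0^{P_0(n)}$, so the iterates may all have the same degree. We study the almost everywhere behavior of these averages when $w$ is the von Mangoldt function $\La$.

\subsubsection{Unweighted ergodic averages}
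For $w=1$, norm convergence holds for arbitrary polynomials by a theorem of Walsh \cite{W}. Whether \eqref{defA} always converges almost everywhere is a question of Bergelson \cite[Question 9]{Ber96}. Bourgain treated $k=1$ in \cite{B89}, and two linear iterates of one transformation in \cite{B90}. Krause, Mirek and Tao \cite{KMT} treated the iterates $n,P(n)$ of one transformation with $\deg P\ge2$. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} then proved almost everywhere convergence and lacunary variational inequalities for commuting transformations and any polynomials of distinct degrees.

\subsubsection{Prime-weighted ergodic averages}
For $w=\La$, norm convergence is due to Wooley and Ziegler \cite{WZ} for one transformation, and follows from \cite{FHK,W} for commuting ones. The pointwise theory for $k=1$ goes back to Bourgain \cite{B88}, Wierdl \cite{Wie} and Nair \cite{Nair}; see \cite{Tro} for variational inequalities. In the bilinear case, Krause, Mousavi, Tao and Ter\"av\"ainen \cite{KMTT} handled the iterates $n,P(n)$ with $\deg P\ge2$, and Fornal and Krause \cite{FK} handled two linear iterates. Mirek, Wan and Wright \cite{MWW} asked the following.

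\begin{question}\label{Q1}
Let $T$ be an invertible measure-preserving transformation of a probability space, and let $P_1,\ldots,P_k\in\Z[n]$. Do the averages $\frac1N\sum_{n\le N}\La(n)\prod_{i=1}^k f_i(T^{P_i(n)}x)$ converge almost everywhere for all bounded $f_1,\ldots,f_k$?
\end{question}

Their main theorem gives a positive answer for polynomials of distinct degrees, together with $r$-variational inequalities for $r>2$ along lacunary sets of scales. The theorems of \cite{KMTT,FK,MWW} all concern a single transformation.

\subsubsection{Statement of the main results}
Our first theorem removes the restrictions to one transformation and to lacunary scales. The norm $\V^r$ is defined in \eqref{defV}.

\begin{thm}\label{thmA}
Let $w\in\{\La,1\}$ and $k\ge1$, and let $P_1,\ldots,P_k\in\Z[n]$ be nonconstant with distinct degrees. Let $1<q_1,\ldots,q_k<\infty$ satisfy $\frac1{q_1}+\cdots+\frac1{q_k}=\frac1q\le1$. In every system, and for all $f_i\in L^{q_i}(X)$, the averages $A_N=A_{N,w}(f_1,\ldots,f_k)$ have the following properties.
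\begin{itemize}
\item[\rm(i)] (Mean ergodic theorem) They converge in $L^q(X)$ as $N\to\infty$.
\item[\rm(ii)] (Pointwise ergodic theorem) They converge almost everywhere.
\item[\rm(iii)] (Maximal ergodic theorem) $\|\sup_{N}|A_N|\|_{L^q(X)}\les\prod_i\|f_i\|_{L^{q_i}(X)}$.
\item[\rm(iv)] (Variational ergodic theorem) For every $r>2$,
\[
\big\|\V^r(A_N:N\in\Z_+)\big\|_{L^q(X)}\les\prod_i\|f_i\|_{L^{q_i}(X)}.
\]
\end{itemize}
The constants depend only on the polynomials and the exponents.
\end{thm}

Our second theorem goes beyond iterates of distinct degrees.

\begin{thm}\label{thmB}
Let $w\in\{\La,1\}$ and $k\ge1$, and let $P_0,\ldots,P_k\in\Z[n]$ be nonconstant with distinct degrees. Let $1<q_0,\ldots,q_k<\infty$ satisfy $\frac1{q_0}+\cdots+\frac1{q_k}=\frac1q<1$. Then {\rm(i)--(iv)} hold for $B_{N,w}(f_0,\ldots,f_k)$, in every system and for all $f_i\in L^{q_i}(X)$.
\end{thm}

\begin{cor}\label{cor}
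Let $k\ge2$. The answer to Question \ref{Q1} is positive whenever one of the polynomials $0,P_1,\ldots,P_k$ differs from the other $k$ by nonconstant polynomials of distinct degrees.
\end{cor}

If the distinguished polynomial is $0$, this is the case treated in \cite{MWW}. If it is $P_j$, apply Theorem \ref{thmB} with all transformations equal to $T$, with $P_j$ as the common polynomial, and with $P_i-P_j$ ($i\ne j$) as the others. Some comments are in order.

\begin{enumerate}
\item Taking $T_1=\cdots=T_k$ in Theorem \ref{thmA} and restricting $N$ to a lacunary set gives \cite[Theorem 1.1]{MWW}, with the same exponents. (A constant polynomial only contributes a fixed factor.)
\item Corollary \ref{cor} applies to $n^k,\ n^k+n,\ \ldots,\ n^k+n^{k-1}$, and hence to arbitrarily long families of a single degree. For these we also obtain (iv) for every $r>2$.
\item As observed in \cite{KMPWW,MWW}, the condition $r>2$ cannot be relaxed. The condition $q>1$ in Theorem \ref{thmB} is needed as well. Indeed, let $T_0$ be the shift on $\Z$, let the other $T_i$ be the identity, and let every $f_i$ be $\ind{\{0\}}$. The maximal function is at least $w(n)/n$ at the point $-P_0(n)$, so it is not in $\ell^1(\Z)$.
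\item We do not answer Question \ref{Q1} in full. Families such as $n,2n,n^2$ or $n^2,2n^2,3n^2$ are outside the scope of our method, because their averages are not governed by frequencies close to rationals with small denominators.
\end{enumerate}

\subsection{Reduction to the integer shift system}
Part (iv) implies (ii) and (iii), and these imply (i) by dominated convergence. We prove the two theorems together, and refer to them as \emph{case A} and \emph{case B}. Let $I=\{1,\ldots,k\}$ in case A and $I=\{0,\ldots,k\}$ in case B, and write $f=(f_i)_{i\in I}$. Let $\cA_Nf$ denote the average \eqref{defA} or \eqref{defB} on $X=\Z^I$, where $T_ix=x+e_i$. Since the exponents satisfy the H\"older relation, Calder\'on's transference principle \cite{Cal} (see \cite[Proposition 3.2]{KMT} for the multilinear form) reduces (iv) to the following statement.

\begin{thm}\label{thmZ}
Under the hypotheses of Theorem \ref{thmA} or Theorem \ref{thmB}, and for $2<r<\infty$,
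\[
\big\|\V^r(\cA_Nf:N\in\Z_+)\big\|_{\ell^q(\Z^I)}\les\prod_{i\in I}\|f_i\|_{\ell^{q_i}(\Z^I)}.
\]
\end{thm}

\subsection{Overview of the proof}
We use the multilinear circle method of \cite{KMT,KMPWW}. In \cite{MWW} the weight $\La$ is replaced by a Cram\'er approximant depending on $N$. The resulting bounds are weaker than polynomial, and this is compensated by a $p$-adic $L^{\rm p}$-improving inequality. That inequality has no counterpart of the same strength on $\Z^I$, where each function is averaged in one direction only.

We let the approximant depend on the size of the major arcs instead. At denominators up to $Q$ we use the Heath-Brown approximant of level $Q^\kappa$, with $\kappa$ small. Doubling $Q$ then changes the arithmetic part of the average by an operator $\cD_Q$ which does not depend on $N$ and has norm $O(Q^{-c})$. Thus all major arc bounds are polynomial in $Q$. The weight $\La$ itself enters only once, through Leng's estimate for its Gowers norms.

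Next we show that an operator which is local at a scale polynomial in $Q$ acts on \emph{sequences} of functions of finite variation, with a loss of only $Q^\eps$. This is a version of the norm interchanging inequality of \cite{KMPWW}. In case B, one of the major arc projections acts after the functions have been multiplied, so its input changes with the scale. We handle it by proving a multifrequency L\'epingle inequality with varying input (Proposition \ref{multi}). The change in the major arc model is a composition of these maps, and the gain from $\cD_Q$ survives for every $r>2$.

\subsection{Organization}
Section \ref{s2} contains notation and the results we quote. Section \ref{s3} gives the estimates at a single scale. In Section \ref{s4} we deduce Theorem \ref{thmZ} from two major arc estimates. These are proved in Section \ref{s6}, using the variational inequalities of Section \ref{s5}.

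\section{Notation and preliminaries}\label{s2}

\subsection{Basic notation}
We write $[N]=\Z\cap(0,N]$, $e(t)=e^{2\pi{\rm i}t}$, $d_i=\deg P_i$ and $d=\max_i d_i$. Translating the functions, we may assume that $P_i(0)=0$. Implied constants, and the constants $c,C>0$, may depend on the polynomials and the exponents, and on $\eps>0$ when it appears. The letters $M,Q,S$ denote powers of two, which are at least $2$ unless stated otherwise. The functions $f_i$ are finitely supported, and they are normalized by $\|f_i\|_{q_i}=1$ for the exponents under discussion.

\subsection{Variation norms}
For a family $(a_t)$ indexed by an ordered set, and $1\le r<\infty$, let
\begin{equation}\label{defV}
\V^r(a):=\sup_t|a_t|+\sup_{t_0<\cdots<t_J}\Big(\sum_{j<J}|a_{t_{j+1}}-a_{t_j}|^r\Big)^{1/r}.
\end{equation}
For $1\le\rho\le r$ we have
\begin{equation}\label{Vprop}
\V^r(ab)\le\V^r(a)\V^r(b),\qquad \V^r(a)\les\V^\rho(a)^{\rho/r}\big(\sup_t|a_t|\big)^{1-\rho/r}.
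\end{equation}

\subsection{Multiplier operators}
Fix a smooth even function $\eta$, nonincreasing on $[0,\infty)$, with $\ind{[-1/2,1/2]}\le\eta\le\ind{[-1,1]}$. A function supported in $[-1/4,1/4]$ is identified with its periodization on $\T=\R/\Z$. For $m:\T\to\mathbb C$, let $m(D_i)$ be the Fourier multiplier acting in the $i$th variable, with the convention that $e(u\xi)$ is the symbol of $g\mapsto g(\cdot+ue_i)$. For a tuple $(m_i)_{i\in I}$ put
\[
\cT[m_i]f:=\prod_{i=1}^k m_i(D_i)f_i\quad\text{(case A)},\qquad
\cT[m_i]f:=m_0(D_0)\Big(f_0\prod_{i=1}^k m_i(D_i)f_i\Big)\quad\text{(case B)}.
\]
Fix an even integer $p_0$ such that $(p_0',p_0)$ contains every finite $q_i$, and also $q$ in case B. Let $\|m\|$ be the multiplier norm on $\ell^{p_0}(\Z)$, which dominates the norm on $\ell^p(\Z)$ for $p_0'\le p\le p_0$, and let $\mm=\prod_{i\in I}\|m_i\|$.

For a weight $v$ and $0\le\tau\le2$, define
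\begin{equation}\label{defSigma}
Y_n:=\cT\big[e(P_i(n)\xi)m_i(\xi)\big]f,\qquad
\Sigma^\tau_{M,v}[m_i]f:=\frac1M\sum_{n\in[\tau M]}v(n)Y_n.
\end{equation}
Thus $\cA_{\tau M}=\tau^{-1}\Sigma^\tau_{M,w}[1]$. In case B,
\begin{equation}\label{dual}
\sum_xg(x)Y_n(x)=\sum_xf_0(x)\,(m_0(-D_0)g)(x-P_0(n)e_0)\prod_{i=1}^k(m_i(D_i)f_i)(x+P_i(n)e_i).
\end{equation}
So at a fixed scale, case B is adjoint to case A for the family $-P_0,P_1,\ldots,P_k$.

Let $\cR_Q\subset\T$ be the set of fractions with denominator at most $Q$, and put
\[
\Pi_Q\psi(\xi):=\sum_{\theta\in\cR_Q}\psi(\xi-\theta).
\]

\subsection{Results from the literature}
We rely on three deep theorems. In the first two, $Q\ge1$ is any real number.

\begin{thm}[Multilinear Weyl inequality {\cite[Theorem 6.1]{KMPWW}}]\label{weyl}
In case A with $q>1$, there is $c>0$ with the following property. If for some $j$ the Fourier transform of $g_j\in\ell^{q_j}\cap\ell^2$ in the $j$th variable vanishes within distance $QN^{-d_j}$ of $\cR_Q$, then
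\[
\|A_{N,1}(g_1,\ldots,g_k)\|_{\ell^q(\Z^k)}\les(Q^{-c}+N^{-c})\prod_i\|g_i\|_{\ell^{q_i}(\Z^k)}.
\]
\end{thm}

\begin{thm}[Ionescu--Wainger theorem {\cite[Theorem 3.3]{KMPWW}}; see also \cite{KMSZ}]\label{IW}
If $\psi$ is supported in $\{|\xi|\le(4p_0Q^{p_0})^{-1}\}$, then $\|\Pi_Q\psi\|\les Q^\eps\|\psi(D)\|_{L^{p_0}(\R)\to L^{p_0}(\R)}$ for every $\eps>0$.
\end{thm}

\begin{thm}[Gowers uniformity of the primes {\cite[Section 5]{Leng}}]\label{leng}
Let $z=\exp((\log N)^{1/10})$ and $\La_{\rm Cr}(n)=\prod_{p<z}\frac p{p-1}\ind{p\nmid n}$. For all $s\ge2$ and $A>0$,
\[
\|\La-\La_{\rm Cr}\|_{U^s[N]}\les_{s,A}(\log N)^{-A}.
\]
\end{thm}

Theorem \ref{leng} rests on the inverse theorem of Leng, Sah and Sawhney \cite{LSS}. In the form stated, the contribution of a possible Siegel zero has been removed as in \cite{TT} using Siegel's theorem, so our constants are ineffective when $w=\La$.

We also use multilinear complex interpolation, in which the target exponent may be less than one \cite[Section 7.2]{G2}; maximal operators are linearized before we interpolate. Finally, we use the sampling principle \cite[Proposition 2.1]{MSW}. It says that for a multiplier supported in $[-1/4,1/4]$, with values in the operators between two finite-dimensional normed spaces, the $\ell^p(\Z)$ norm is at most an absolute constant times the $L^p(\R)$ norm, for $1\le p\le\infty$.

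\section{Multilinear Weyl inequality with Heath-Brown weight}\label{s3}

The Heath-Brown approximant of level $R\ge1$ is
\[
\La_R(n):=\sum_{m\le R}\frac{\mu(m)}{\varphi(m)}\sum_{b\in[m],\ (b,m)=1}e(bn/m).
\]
It is a combination of the characters $e(\beta n)$, $\beta\in\cR_R$, and the absolute values of the coefficients sum to at most $R$. Put $w_Q:=\La_{Q^\kappa}$ if $w=\La$, and $w_Q:=1$ if $w=1$. In this section we also allow $q_0=\infty$ in case B.

\begin{thm}\label{single}
There are $\kappa\in(0,1/2]$, $c>0$ and $C_0\ge1$ such that, for $M\ge Q^{C_0}$,
\[
\big\|\V^2\big(\Sigma^\tau_{M,v}[m_i]f:\tau\in[0,2]\big)\big\|_q\les Q^{-c}\mm
\]
in each of the following situations:
\begin{itemize}
\item[\rm(a)] $v\in\{1,w_Q\}$, and some $m_j$ vanishes within distance $QM^{-d_j}/2$ of $\cR_Q$;
\item[\rm(b)] $v=w_{2Q}-w_Q$;
\item[\rm(c)] $v=w-w_Q$ and $(\log M)^{C_0}\le Q\le(\log M)^A$. Here $A$ is arbitrary, and only the implied constant depends on it.
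\end{itemize}
\end{thm}

For a weight $v$ let $\Delta_hv(n)=v(n+h)\overline{v(n)}$, and define
\begin{align*}
\|v\|_{a,M}^a&:=\frac1M\sum_{n\in[2M]}|v(n)|^a,\\
\|v\|_{U^s,M}^{2^s}&:=\max_{N\le2M}\frac1{M^{s+1}}\sum_{n,h_1,\ldots,h_s\in\Z}\Delta_{h_1}\cdots\Delta_{h_s}(v\ind{[N]})(n).
\end{align*}

\subsection{Bounds for a fixed truncation}
The first lemma allows us to include the endpoint $q=1$.

\begin{lemma}\label{room}
There is an integer $a\ge2$ such that
\[
Y^*:=\Big(\frac1M\sum_{n\in[2M]}|Y_n|^{a'}\Big)^{1/a'}
\]
satisfies $\|Y^*\|_q\les\mm$. Consequently $\|\Sigma^\tau_{M,v}[m_i]f\|_q\les\|v\|_{a,M}\mm$. In case A the same bounds hold for all exponents close enough to $(q_1,\ldots,q_k)$, even if the corresponding $q$ is less than one.
\end{lemma}

\begin{proof}
We have $\|Y_n\|_q\le\mm$. If $q>1$, take $a'<q$ and apply Minkowski's inequality. Suppose that $q=1$, so that we are in case A with $k\ge2$. Let $N=2M$ and
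\[
K(\xi_1,\xi_2)=\frac1N\sum_{n\in[N]}e(-\xi_1P_1(n)+\xi_2P_2(n)).
\]
Then $N^{2b}\|K\|_{2b}^{2b}$ counts the solutions in $[N]^{2b}$ of $\sum_{j\le b}(P_i(n_j)-P_i(n_j'))=0$, $i=1,2$. Put $h_l=\sum_j(n_j^l-(n_j')^l)=O(N^l)$ for $l\le d$. The two equations determine $h_{d_1}$ and $h_{d_2}$ from the other $h_l$. For large $b$, Vinogradov's mean value theorem \cite{Vau} shows that each vector $(h_l)$ arises $O(N^{2b-d(d+1)/2})$ times. Hence $\|K\|_{2b}^{2b}\les N^{-d_1-d_2}$.

Define $p<2$ by $2/p-1=1/(2b)$. By the Hausdorff--Young inequality, for $g_1,g_2\ge0$ on $\Z^2$,
\[
\|A_{N,1}(g_1,g_2)\|_1\le\|K\|_{2b}\|\widehat{g_1}\|_{p'}\|\widehat{g_2}\|_{p'}\les N^{-(d_1+d_2)(2/p-1)}\|g_1\|_p\|g_2\|_p.
\]
On a box $\Omega$ with sides $N^{d_1}$ and $N^{d_2}$, H\"older's inequality now gives
\[
\|A_{N,1}(g_1,g_2)\|_{\ell^{p/2}(\Omega)}\les\|g_1\|_{\ell^p(C\Omega)}\|g_2\|_{\ell^p(C\Omega)}.
\]
Summing over such boxes and over the remaining coordinates, we see that $A_{N,1}$ is uniformly bounded for the reciprocal exponents $(1/p,1/p,0,\ldots,0)$. It is also bounded on the simplex $\{\alpha_i\ge0,\ \sum\alpha_i\le1\}$. The convex hull of this point and the simplex contains a neighborhood of $(1/q_i)_i$. Since $(Y^*)^{a'}$ is twice the average $A_{N,1}$ of the functions $|m_i(D_i)f_i|^{a'}$, the lemma follows by interpolation once $a$ is large.
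\end{proof}

The next lemma is a form of the comparison estimate of Frantzikinakis, Host and Kra \cite{FHK} which is valid in infinite measure.

\begin{lemma}\label{vN}
There are integers $s,a\ge2$ and $\vartheta\in(0,1)$ such that
\[
\|\Sigma^\tau_{M,v}[m_i]f\|_q\les\|v\|_{U^s,M}^{\vartheta}\|v\|_{a,M}^{1-\vartheta}\mm.
\]
\end{lemma}

\begin{proof}
By \eqref{dual} it suffices to treat case A, and we may take $m_i=1$. Replace $v$ by $v\ind{[\tau M]}$ and fix $L\in\Z_+$. For a finite set $\cG\ni0$ of polynomial maps $\Z\to\Z^k$ vanishing at $0$, let
\[
\mathcal I(v,\cG):=\sup\frac1{ML}\Big|\sum_{x,n}v(n)\prod_{g\in\cG}F_g(x+g(n))\Big|,
\]
where the supremum is over $1$-bounded functions $F_g$, each supported on at most $L$ points. If $\cG\ne\{0\}$, choose a nonzero $g_*\in\cG$ of least degree. The Cauchy--Schwarz inequality in $x$, followed by the substitution $x\mapsto x-g_*(n)$, gives
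\begin{equation}\label{PET}
\mathcal I(v,\cG)^2\le\frac1M\sum_{|h|<2M}\mathcal I(\Delta_hv,\cG_h),
\end{equation}
where $\cG_h$ consists of the maps $g-g_*$ and $g(\cdot+h)-g(h)-g_*$ with $g\in\cG\setminus\{0\}$. For $\cG=\{0\}$ we have $\mathcal I(v,\cG)=M^{-1}|\sum_nv(n)|$, and \eqref{PET} holds with $\cG_h=\{0\}$.

This is Bergelson's PET induction \cite{Ber87}. In passing from $\cG$ to $\cG_h$, the number of distinct leading coefficients drops by one in degree $\deg g_*$ and is unchanged in higher degrees, while the size of the set at most doubles. So there is $s\ge2$, depending only on $k$ and $d$, such that every branch starting from $\cG=\{0,P_1e_1,\ldots,P_ke_k\}$ has reached $\{0\}$ after $s-1$ steps. Iterating \eqref{PET} yields $\mathcal I(v,\cG)\les\|v\|_{U^s,M}$.

Now let $F_0,\ldots,F_k$ be $1$-bounded with supports of size at most $2^{b_0},\ldots,2^{b_k}$. Let $b_+$ and $b_-$ be the largest and smallest of the $b_i$. With $\vartheta_0=1/(2k+2)$,
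\begin{align*}
\Big|\sum_xF_0\,\Sigma^\tau_{M,v}[1](F_1,\ldots,F_k)\Big|
&\les\min\big(\|v\|_{U^s,M}2^{b_+},\ \|v\|_{1,M}2^{b_-}\big)\\
&\le\|v\|_{U^s,M}^{\vartheta_0}\|v\|_{1,M}^{1-\vartheta_0}\,2^{-\vartheta_0(b_+-b_-)}\prod_{i=0}^k2^{b_i/(k+1)}.
\end{align*}
By decreasing rearrangement, any $g\in\ell^{k+1}$ is a sum $\sum_{b\ge0}c_bF_b$, where $F_b$ is $1$-bounded with support of size at most $2^b$, and $\sum_b2^b|c_b|^{k+1}\les\|g\|_{k+1}^{k+1}$. Summing with H\"older's inequality proves the lemma when every $q_i$ equals $k+1$. Interpolation with Lemma \ref{room} gives the general case.
\end{proof}

As in \cite{KMTT,MWW}, a linear phase can be absorbed into the functions.

\begin{lemma}\label{twist}
Let $Q\le M$, let $\beta$ be a fraction with denominator at most $Q^{1/2}$, and let $v(n)=e(\beta n)$. If some $m_j$ vanishes within distance $QM^{-d_j}/2$ of $\cR_Q$, then $\|\Sigma^\tau_{M,v}[m_i]f\|_q\les Q^{-c}\mm$.
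\end{lemma}

\begin{proof}
By \eqref{dual} it suffices to treat case A, and by interpolation with Lemma \ref{room} we may assume $q>1$. The bound is trivial if $Q$ is bounded or if $\tau\le Q^{-1/(2d)}$. Otherwise $N=\tau M$ satisfies $N\ge Q^{1/2}$ and $Q^{1/2}N^{-d_j}\le QM^{-d_j}$. Put $g_i=m_i(D_i)f_i$.

Suppose that one polynomial is linear, say $P_1(n)=bn$. Replacing $g_1$ by $e(\beta x_1/b)g_1$ removes the weight, up to a unimodular factor in the output. It shifts the spectrum of $g_1$ by a fraction with denominator at most $|b|Q^{1/2}$. So Theorem \ref{weyl} applies with $Q^{1/2}/(2|b|)$ in place of $Q$.

If no polynomial is linear, add a coordinate $y$ and the polynomial $P_{k+1}(n)=n$. Apply Theorem \ref{weyl} to the functions $g_i(x)\ind{[2M]}(y)$, $i\in[k]$, and $h(x)e(\beta y)\ind{[4M]}(y)$, with $q_{k+1}=2q'$. For $y\in[2M]$ their average is $h(x)e(\beta y)A_{N,v}(g_1,\ldots,g_k)(x)$. Hence
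\[
\|hA_{N,v}(g_1,\ldots,g_k)\|_{\tilde q}\les Q^{-c}\mm\,\|h\|_{2q'},\qquad\frac1{\tilde q}=\frac1q+\frac1{2q'}<1.
\]
Taking the supremum over $h$ completes the proof.
\end{proof}

\subsection{Gowers norms of the approximants}
Related estimates for Heath-Brown models appear in \cite{KMTT,FFKLMS}.

\begin{lemma}\label{HB}
Fix integers $s,a\ge2$ and let $\gamma=2^{-s-1}$. There is $C$ such that, for $1\le R\le R'$ and $M\ge(R')^C$,
\[
\|\La_R\|_{2a,M}\les(\log2R)^C,\qquad\|\La_{R'}-\La_R\|_{U^s,M}\les R^{-\gamma}.
\]
Moreover, $\|\La-\La_R\|_{U^s,M}\les_AR^{-\gamma}$ whenever $1\le R\le(\log M)^A$.
\end{lemma}

\begin{proof}
Let $\la_p(n)=\frac p{p-1}\ind{p\nmid n}-1$, and $\la_m=\prod_{p\mid m}\la_p$ for squarefree $m$. Then $\La_R$ is the sum of $\la_m$ over squarefree $m\le R$. We have $|\la_p|\le1$, $\E\la_p=0$ and $\E|\la_p|=2/p$, where $\E$ denotes the mean over a period. Write $\|\cdot\|_{U^s}$ for the Gowers norm over a period.

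Two distinct vertices of the cube $(n+\omega\cdot h)_{\omega\in\{0,1\}^s}$ are independent modulo $p$. Therefore $\E\prod_{\omega\in\Omega}\la_p(n+\omega\cdot h)$ vanishes if $\#\Omega=1$, and is at most $4/p^2$ in modulus if $\#\Omega\ge2$. Let $\mathcal S$ be a finite set of squarefree integers exceeding $R$. Expand the Gowers norm, use the Chinese remainder theorem, and insert the factor $(m/R)^{1/2}\ge1$ at one vertex. This gives
\begin{equation}\label{rankin}
\Big\|\sum_{m\in\mathcal S}\la_m\Big\|_{U^s}^{2^s}\le R^{-1/2}\prod_p\big(1+O(p^{-3/2})\big)\les R^{-1/2}.
\end{equation}
In the same way, $\E\La_R^{2a}\le\prod_{p\le R}(1+O(1/p))\les(\log2R)^C$.

Suppose that $v=\sum_{l\le H}c_l\ind{l\mid n}$ with $\sum|c_l|\le H^3$. Each term in the expansion of its Gowers norm is periodic with period at most $H^{2^s}$. Counting lattice points in residue classes gives
\begin{equation}\label{period}
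\|v\|_{U^s,M}^{2^s}\les\|v\|_{U^s}^{2^s}+H^C/M,
\end{equation}
and similarly for the moment of order $2a$. This proves the first two estimates.

For the last estimate we may assume that $M$ is large. Truncations at $N\le M^{1/2}$ contribute $O(M^{-c})$. Let $M^{1/2}\le N\le2M$, and take $z$ and $\La_{\rm Cr}$ from Theorem \ref{leng}. Since $R<z$ and $\La_{\rm Cr}=\prod_{p<z}(1+\la_p)$, the bound \eqref{rankin} applies to $\La_{\rm Cr}-\La_R$. Let $u(n)$ be the number of primes $p<z$ dividing $n$, let $J=\lfloor(\log M)^{1/2}\rfloor$, and consider Brun's truncation
\[
b(n):=\prod_{p<z}\frac p{p-1}\cdot\sum_{j=0}^J(-1)^j\binom{u(n)}j.
\]
Then $|\La_{\rm Cr}-b|\les2^{-J}4^{u}\log M$. For $t\ge1$, the mean of $t^{u}$ over $[N]$ or over a period is at most $\prod_{p<z}(1+t/p)$. So in both settings the $L^{2^s}$ norm of $\La_{\rm Cr}-b$, and hence its $U^s$ norm, is $O(2^{-J}(\log M)^C)$. Finally, \eqref{period} applies to $b-\La_R$ with $H=z^J=M^{o(1)}$. The claim follows from Theorem \ref{leng} and the triangle inequality.
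\end{proof}

\subsection{Proof of Theorem \ref{single}}
Take $a$ large enough for Lemmas \ref{room} and \ref{vN}, and let $\kappa=\min(c,1)/2$ with $c$ from Lemma \ref{twist}. If $C_0$ is large, Lemma \ref{HB} gives $\|v\|_{2a,M}\les Q^{1/C_0}$ in all three situations. Also
\[
\sup_\tau\|\Sigma^\tau_{M,v}[m_i]f\|_q\les Q^{-c_1}\mm
\]
for some $c_1\in(0,1)$ which does not depend on the large constant $C_0$. This follows from Lemma \ref{twist} in situation (a), and from Lemmas \ref{vN} and \ref{HB} in (b) and (c).

Write $\Sigma^\tau=\Sigma^\tau_{M,v}[m_i]f$, and divide $[0,2]$ into $L=\lceil Q^{c_1/2}\rceil$ equal intervals. By H\"older's inequality,
\[
\sup_\tau|\Sigma^\tau|\les\sum_{l\in[L]}|\Sigma^{2l/L}|+L^{-1/(2a)}\|v\|_{2a,M}Y^*,\qquad
\V^1(\Sigma^\tau)\les\|v\|_{2a,M}Y^*.
\]
The theorem follows from Lemma \ref{room} and \eqref{Vprop} once $C_0$ is large enough.\qed

\section{Proof of Theorem \ref{thmZ}: reduction to the major arcs}\label{s4}

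\subsection{Model operators}
For $\theta\in\cR_Q^I$, let $G_Q(\theta)$ be the mean value of the periodic sequence $w_Q(n)e(\sum_i\theta_iP_i(n))$. Then
\begin{equation}\label{Gsum}
\sum_{\theta\in\cR_Q^I}|G_Q(\theta)|\le Q^{2k+3}.
\end{equation}
From now on we write each real $N\ge2$ as $N=\tau M$ with $1\le\tau<2$, and we define
\begin{gather*}
\cB_Q[\psi_i]:=\sum_{\theta\in\cR_Q^I}G_Q(\theta)\cT[\psi_i(\xi-\theta_i)],\qquad
\psi^S_{i,M,t}(\xi):=e(P_i(Mt)\xi)\,\eta(M^{d_i}\xi/S),\\
\cM_N^{Q,S}:=\frac1\tau\int_0^\tau\cB_Q[\psi^S_{i,M,t}]\,dt.
\end{gather*}

\begin{lemma}\label{approx}
Let $Q\ge1$, and let $\chi_i(\xi)=\eta(\la_i\xi)$ with $\la_i\ge4$. Then
\[
\Big\|\sup_{\tau\le2}\Big|\Sigma^\tau_{M,w_Q}[\Pi_Q\chi_i]f-\int_0^\tau\cB_Q[e(P_i(Mt)\xi)\chi_i]f\,dt\Big|\Big\|_q
\les\frac{Q^{3k+5}}M\Big(1+\sum_i\frac{M^{d_i}}{\la_i}\Big).
\]
\end{lemma}

\begin{proof}
For $\theta\in\cR_Q^I$ and $0\le u\le2M$, let
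\begin{align*}
H_\theta(u)&=\cT\big[e(P_i(u)(\xi-\theta_i))\chi_i(\xi-\theta_i)\big]f,\\
E_\theta(u)&=\sum_{n\in[u]}w_Q(n)e\Big(\sum_i\theta_iP_i(n)\Big)-uG_Q(\theta).
\end{align*}
The difference to be estimated is $M^{-1}\sum_\theta\int_0^{\tau M}H_\theta\,dE_\theta$. Expanding $w_Q$ into characters gives sequences of period at most $Q^{k+2}$, so $|E_\theta|\les Q^{k+3}$. Estimating kernels in $\ell^1$ gives $\|H_\theta(0)\|_q\les1$ and $\|H_\theta'(u)\|_q\les\sum_iM^{d_i-1}/\la_i$. It remains to integrate by parts and sum over at most $Q^{2k+2}$ values of $\theta$.
\end{proof}

The next two propositions describe the effect of doubling $Q$ and of doubling $S$. They play the roles of the low-frequency and high-frequency cases in \cite{KMPWW,MWW}.

\begin{prop}[Arithmetic increments]\label{arith}
Let $b\in\Z_+$ and $S=(2Q)^b$. There are $c>0$ and $C\in\Z_+$, which may depend on $b$, such that
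\[
\big\|\V^r(\cM_N^{2Q,S}f-\cM_N^{Q,S}f:N\ge Q^C)\big\|_q\les_bQ^{-c}.
\]
\end{prop}

\begin{prop}[Continuous increments]\label{cont}
There are $c>0$ and $C\in\Z_+$ such that
\begin{align}
\big\|\V^r(\cM_N^{Q,S}f:N\ge S^C)\big\|_q&\les Q^{2k+3}(\log S)^{k+1},\label{cont1}\\
\big\|\V^r(\cM_N^{Q,2S}f-\cM_N^{Q,S}f:N\ge S^C)\big\|_q&\les Q^{2k+3}S^{-c}.\label{cont2}
\end{align}
\end{prop}

\subsection{Proof of Theorem \ref{thmZ}, assuming Propositions \ref{arith} and \ref{cont}}
Choose $b$ with $bc\ge2k+4$, where $c$ is the constant in \eqref{cont2}, and put $\cM_N^Q=\cM_N^{Q,Q^b}$. The two propositions give new constants $c,C$ such that
\begin{equation}\label{incr}
\big\|\V^r(\cM_N^{2Q}f-\cM_N^Qf:N\ge Q^C)\big\|_q\les Q^{-c}.
\end{equation}
Let $A$ be large, and let $Q_M$ be the largest power of two not exceeding $(\log M)^A$. Finitely many $N\in\Z_+$ can be discarded, so we may assume $M\ge M_0$ with $M_0$ as large as we please. In particular, $M$ exceeds any fixed power of $Q_M$. Write
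\[
\cA_Nf=\cM_N^2f+\sum_{2\le Q<Q_M}(\cM_N^{2Q}f-\cM_N^Qf)+\mathcal E_N,\qquad\mathcal E_N:=\cA_Nf-\cM_N^{Q_M}f.
\]
The first term is controlled by \eqref{cont1}. For fixed $Q$, the condition $Q<Q_M$ restricts $N$ to a half-line contained in $[Q^C,\infty)$. Hence the second term is controlled by summing \eqref{incr} over $Q$.

To treat $\mathcal E_N$, fix $M$, and let $Q=Q_M$ and $\pi_i=\Pi_Q\big(\eta(M^{d_i}\,\cdot\,/Q^b)\big)$. Theorem \ref{IW} gives $\|\pi_i\|\les Q^\eps$. We have
\[
\tau\mathcal E_N=\Sigma^\tau_{M,w-w_Q}[1]f+\big(\Sigma^\tau_{M,w_Q}[1]-\Sigma^\tau_{M,w_Q}[\pi_i]\big)f+\big(\Sigma^\tau_{M,w_Q}[\pi_i]-\tau\cM_N^Q\big)f.
\]
Theorem \ref{single}(c) applies to the first term. The second telescopes into $\#I$ terms, each containing a multiplier $1-\pi_j$, so Theorem \ref{single}(a) applies to it. For the third term, the supremum in $\tau$ has norm $O(Q^C/M)$ by Lemma \ref{approx}, and its $\V^1$ has norm $O(Q^C)$ by Minkowski's inequality. Using \eqref{Vprop} we obtain
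\[
\|\V^2(\mathcal E_N:M\le N<2M)\|_q\les_AQ_M^{-c_2},
\]
with $c_2>0$ independent of $A$. This is summable over dyadic $M$ when $Ac_2>1$.\qed

\section{Variational inequalities for varying inputs}\label{s5}

In this section sequences are finite, and the bounds do not depend on their length.

\subsection{Local operators}
We begin with a multilinear Rademacher--Menshov inequality; compare \cite{KMT,MWW}. Let $\cD$ be an $l$-linear form, and let $(F_{i,n})_{0\le n\le2^J}$, $i\in[l]$, be sequences with $F_{i,0}=0$. For a dyadic interval $\omega=(n,n']\subset(0,2^J]$, put $F_i(\omega)=F_{i,n'}-F_{i,n}$. Then
\begin{equation}\label{RM}
\V^2\big(\cD(F_{1,n},\ldots,F_{l,n})\big)\les_l\sum_{0\le b_1,\ldots,b_l\le J}\Big(\sum_{\substack{\omega_1,\ldots,\omega_l\\|\omega_i|=2^{b_i}}}|\cD(F_1(\omega_1),\ldots,F_l(\omega_l))|^2\Big)^{1/2}.
\end{equation}
To see this, write the increment from $n$ to $n'$ as a sum of $l$ terms, the $j$th of which has $F_{j,n'}-F_{j,n}$ in the $j$th slot. Split each of $(0,n]$, $(0,n']$ and $(n,n']$ into dyadic intervals, with at most two of each length. For fixed $j$ and fixed lengths, an increment uses at most $2^l$ tuples $(\omega_i)$, all with $\omega_j\subset(n,n']$. Disjoint increments therefore use different tuples, and \eqref{RM} follows from Minkowski's inequality.

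If $\cD:\prod_i\ell^{q_i}\to\ell^q$ is an $l$-linear operator with $1/q=\sum_i1/q_i$ and $q_i<\infty$, then Khintchine's inequality in each index gives the Marcinkiewicz--Zygmund inequality
\begin{equation}\label{MZ}
\Big\|\Big(\sum_{a_1,\ldots,a_l}|\cD(g_{1,a_1},\ldots,g_{l,a_l})|^2\Big)^{1/2}\Big\|_q\les\|\cD\|\prod_i\Big\|\Big(\sum_a|g_{i,a}|^2\Big)^{1/2}\Big\|_{q_i}.
\end{equation}
The following lemma is modeled on the norm interchanging inequality in \cite[Section 7]{KMPWW}, which in turn uses the entropy argument of \cite{B89}.

\begin{lemma}\label{local}
Let $1<q_i<\infty$ and $1/q=\sum_{i\in[l]}1/q_i\le1$. Let
\[
\cD(g_1,\ldots,g_l)(x)=\sum_yK(y)\prod_{i\in[l]}g_i(x+y_i)
\]
be an operator on a lattice of fixed dimension, with $\sum_y|K(y)|(1+|y|)\le H$ and $H\ge2$. For all $r>2$ and $\eps>0$ there is $\rho>2$, independent of $K$ and $H$, such that
\[
\big\|\V^r\big(\cD(F_{1,n},\ldots,F_{l,n})\big)\big\|_q\les H^\eps\big(\|\cD\|+H^{-1}\big)\prod_i\|\V^\rho(F_{i,n})\|_{q_i}.
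\]
\end{lemma}

\begin{proof}
Fix $r_0\in(2,r)$ and let $2<\rho\le r_0$. The part of $K$ with $|y|>H^2$ has $\ell^1$ norm at most $H^{-1}$, so it is handled by \eqref{Vprop} and H\"older's inequality. Let $\cD'$ be the remaining operator; its norm is at most $\delta:=\|\cD\|+H^{-1}$. Partition the lattice into cubes of side $\lceil H^2\rceil$. By H\"older's inequality we may assume that all $F_{i,n}$ are supported in the triple of one cube, which has $h\le H^C$ points. Normalize $\|\V^\rho(F_{i,n})\|_{q_i}=1$. Then $\V^{r_0}(F_{i,n}(y))\le1$ for every $i$ and $y$.

Define $\gamma$ by $\gamma^{1-r_0/r}=h^{-l}$. Let $n_1$ be the first index, and let $n_{a+1}$ be the first $n>n_a$ such that $|F_{i,n}(y)-F_{i,n_a}(y)|>\gamma$ for some $i$ and $y$. This selects $L\le1+lh\gamma^{-r_0}\le H^C$ indices, with $C$ independent of $\rho$. Put $F'_{i,n}=F_{i,n_a}$ for $n_a\le n<n_{a+1}$. By \eqref{Vprop},
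\[
\V^r\Big(\prod_iF_{i,n}(y_i)-\prod_iF'_{i,n}(y_i)\Big)\les h^{-l}
\]
for all $y_1,\ldots,y_l$. Expand the inputs into point masses. There are $h^l$ tuples of point masses, and $\cD'$ maps each to a function of norm at most $\delta$. So replacing $F$ by $F'$ costs $O(\delta)$.

Finally, apply \eqref{RM} and \eqref{MZ} to the selected indices. By H\"older's inequality, each square function on the right of \eqref{MZ} is $O(L^{1/2-1/\rho}\V^\rho(F_{i,n}))$. The total is $O(\delta(\log2L)^lL^{l(1/2-1/\rho)})$, which is $O(\delta H^\eps)$ when $\rho$ is close to $2$.
\end{proof}

\subsection{A single frequency}
Call a sequence of symbols \emph{$S$-admissible} if it has the form
\[
\psi_n(\xi)=e(u_n\xi)\,\eta(\la_n\xi),\qquad|u_n|\le S\la_n,\qquad4\le\la_1\le\la_2\le\cdots,
\]
where each ratio $\la_n/\la_1$ is a power of two and no value of $\la_n$ occurs more than twice. Put $\psi_0=0$. Parts (i) and (ii) below are standard facts about shifted operators; see \cite[Appendix B]{KMT}. Part (iii) combines the comparison with martingales from \cite{JSW}, a telescoping argument of the kind used in \cite{Kov}, and the decomposition of sequences of finite variation used in \cite{PX}.

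\begin{lemma}\label{lep}
Let $(\psi_n)$ be $S$-admissible and let $1<p<\infty$. The following hold on $\R$ and on $\Z$.
\begin{itemize}
\item[\rm(i)] If $|c_n|\le1$, then $\sum_nc_n(\psi_n-\psi_{n-1})$ is an $L^p$ multiplier of norm $O(\log S)$.
\item[\rm(ii)] $\|\sup_n|\psi_n(D)G_n|\|_p\les\log S\,\|\sup_n|G_n|\|_p$.
\item[\rm(iii)] If $2<\rho<r$, then $\|\V^r(\psi_n(D)G_n)\|_p\les\log S\,\|\V^\rho(G_n)\|_p$.
\end{itemize}
\end{lemma}

\begin{proof}
By sampling it suffices to work on $\R$, and after a dilation $\la_n=2^{j(n)}$ with $j(n)\in\Z$. The kernels $K_n$ of $\psi_n(D)$ satisfy
\[
\sum_n\int_{|x|>2|y|}|K_n(x-y)-K_n(x)|\,dx\les\sum_n\min\Big(\frac{|y|}{\la_n},\,1,\,\frac{S\la_n}{|y|}\Big)\les\log S.
\]
Since $\sup_n|a_n|\le\V^r(a)\les\sum_n|a_n|$, this is H\"ormander's condition for each of the three operators. By vector-valued Calder\'on--Zygmund theory \cite[Section 5.6]{G1}, it suffices to prove each part for one $p\in(1,\infty]$. Part (ii) is trivial for $p=\infty$. Part (i) holds for $p=2$, because $\eta(\la_n\xi)$ is monotone in $n$ and $\sum_n|\psi_n(\xi)-\eta(\la_n\xi)|\les\log S$.

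We prove (iii) for $p=2$. Suppose first that
\begin{equation}\label{alphabeta}
\sup_n|G_n|\le\alpha V,\qquad\V^1(G_n)\le\beta V,\qquad\|V\|_2=1,\qquad\alpha\le\beta.
\end{equation}
Put $G_0=0$. Let $\E_j$ be the conditional expectation on dyadic intervals of length $2^j$, and let $\mathbb D_j=\E_j-\E_{j+1}$. For integers $i_1\le i_2\le\cdots$,
\begin{equation}\label{tele}
\begin{aligned}
\sum_n\|(\E_{i_n}-\E_{i_{n+1}})G_n\|_2^2
&\le\sum_n\big(\|\E_{i_n}G_n\|_2^2-\|\E_{i_n}G_{n-1}\|_2^2\big)\\
&=\sum_n\operatorname{Re}\langle G_n-G_{n-1},\E_{i_n}(G_n+G_{n-1})\rangle\\
&\le2\alpha\beta\int V\sup_j\E_jV\les\alpha\beta,
\end{aligned}
\end{equation}
by Doob's inequality. Applying this to the even and odd indices separately gives
\begin{equation}\label{tele2}
\sum_n\|\mathbb D_{j(n)+l}G_n\|_2^2\les\alpha\beta\qquad(l\in\Z).
\end{equation}

Let $g$ be in the range of $\mathbb D_{j(n)+l}$. If $l<0$, then $\E_{j(n)}g=0$ and $g$ has a primitive of norm $O(2^l\la_n\|g\|_2)$, so $\|\psi_n(D)g\|_2\les2^l\|g\|_2$. If $l\ge0$, then $\E_{j(n)}g=g$ and $\|g(\cdot-y)-g\|_2^2\les|y|(2^l\la_n)^{-1}\|g\|_2^2$, while $\int K_n=1$. In both cases
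\[
\|(\psi_n(D)-\E_{j(n)})g\|_2\les\min(1,S2^{-|l|})^{1/2}\|g\|_2.
\]
Summing over $l$ and using \eqref{tele2}, we obtain
\begin{equation}\label{compare}
\Big(\sum_n\|(\psi_n(D)-\E_{j(n)})G_n\|_2^2\Big)^{1/2}\les(\alpha\beta)^{1/2}\log S.
\end{equation}

Next write
\[
\E_{j(n)}G_n=\sum_{m\le n}\E_{j(m)}(G_m-G_{m-1})-\sum_{m<n}(\E_{j(m)}-\E_{j(m+1)})G_m.
\]
Call the first sum $b_n$. The dual form of Doob's inequality gives $\|\V^1(b)\|_2\les\beta$. The second sum consists of reverse martingale differences. By \eqref{tele} and L\'epingle's inequality \cite{Lep}, its $\V^{r_0}$ has $L^2$ norm $O((\alpha\beta)^{1/2})$ for any $r_0\in(2,r)$. Together with \eqref{compare} and (ii), this shows that $X_n:=\psi_n(D)G_n=a_n+b_n$, where
\[
\|\V^{r_0}(a)\|_2\les(\alpha\beta)^{1/2}\log S,\qquad\|X^*\|_2\les\alpha\log S,\qquad X^*:=\sup_n|X_n|.
\]
Each increment of $X$ is at most twice the corresponding increment of $a$ or of $b$. Therefore
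\[
\V^r(X)\les(X^*)^{1-r_0/r}\V^{r_0}(a)^{r_0/r}+(X^*)^{1-1/r}\V^1(b)^{1/r},
\]
and H\"older's inequality yields
\begin{equation}\label{restricted}
\|\V^r(X)\|_2\les\alpha(\beta/\alpha)^{r_0/(2r)}\log S.
\end{equation}

In general let $V=\V^\rho(G_n)$, normalized in $L^2$. At each point, the greedy selection used in Lemma \ref{local} approximates $(G_n)$ to within $2^{-m}V$ by a step sequence with at most $2^{\rho m}$ jumps. Taking successive differences, we write $G=\sum_{m\ge0}G^{(m)}$, where $G^{(m)}$ satisfies \eqref{alphabeta} with $\alpha=C2^{-m}$ and $\beta=C2^{(\rho-1)m}$. The bounds \eqref{restricted} are summable in $m$ if we choose $r_0>2$ with $\rho r_0<2r$.
\end{proof}

\subsection{Many frequencies}
We pass to many frequencies by separating small and large scales, as in \cite{KMT,KMPWW}.

\begin{prop}\label{multi}
Let $p_0'\le p\le p_0$, $r>2$ and $\eps>0$. There is $\rho>2$ such that every $S$-admissible sequence with $\la_1\ge8p_0Q^{p_0}$ satisfies
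\[
\big\|\V^r\big((\Pi_Q\psi_n)(D)G_n\big)\big\|_{\ell^p(\Z)}\les Q^\eps\log S\,\|\V^\rho(G_n)\|_{\ell^p(\Z)}.
\]
\end{prop}

\begin{proof}
Let $W=Q!$. There are $L=O(Q^2)$ indices with $\la_n<4W$. For these, apply \eqref{RM} to the bilinear map $(\psi,G)\mapsto(\Pi_Q\psi)(D)G$, and then Khintchine's inequality in both indices. By Lemma \ref{lep}(i) and Theorem \ref{IW}, each signed sum of increments of $\Pi_Q\psi_n$ over disjoint intervals has multiplier norm $O(Q^{\eps/2}\log S)$. So these indices contribute
\[
O\big((\log2L)^2L^{1/2-1/\rho}Q^{\eps/2}\log S\,\|\V^\rho(G_n)\|_p\big),
\]
which is acceptable for $\rho$ close to $2$.

Now consider the indices with $\la_n\ge4W$. Let $\chi(\xi)=\eta(4p_0Q^{p_0}\xi)$, so that $\psi_n=\psi_n\chi$. For $u\in\Z$ put
\[
Z_u:=\sum_{\theta\in\cR_Q}e(-u\theta)\chi(D-\theta).
\]
This operator is $W$-periodic in $u$. It is a translation composed with the multiplier $\Pi_Q(e(u\,\cdot)\chi)$, so its $\ell^p$ norm is $O(Q^{\eps/2})$ by Theorem \ref{IW}. Its kernel satisfies the hypothesis of Lemma \ref{local} with $H=Q^C$. Fix $r_1\in(2,r)$. For a suitable $\rho>2$ we therefore have, uniformly in $u$,
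\begin{equation}\label{Zu}
\|\V^{r_1}(Z_uG_n)\|_p\les Q^\eps\|\V^\rho(G_n)\|_p.
\end{equation}
Expand $\psi_n(\xi)=\sum_{u\in\Z}k_n(u)e(u\xi)$. Then
\begin{align*}
(\Pi_Q\psi_n)(D)G_n(x)&=\sum_uk_n(u)(Z_uG_n)(x+u)\\
&=\frac1W\sum_{v\in[W]}\sum_uWk_n(v+Wu)(Z_vG_n)(x+v+Wu).
\end{align*}
On each coset of $W\Z$, the inner sum is the multiplier with symbol
\[
e\big((u_n-v)\xi/W\big)\,\eta(\la_n\xi/W)
\]
applied to a translate of $Z_vG_n$. These symbols are $2S$-admissible. Lemma \ref{lep}(iii) and \eqref{Zu} complete the proof.
\end{proof}

\section{Major arc estimates}\label{s6}

We first reduce the variation in $N$ to the variation of sequences. Given functions $Y_M(t)$, let $Y^{(t)}$ be the interlaced sequence
\[
\ldots,\ Y_M(0),\ Y_M(t),\ Y_{2M}(0),\ Y_{2M}(t),\ \ldots.
\]
Then
\begin{equation}\label{interlace}
\V^r\Big(\frac1\tau\int_0^\tau Y_M(t)\,dt:N=\tau M\Big)\les\int_0^2\V^r(Y^{(t)})\,dt.
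\end{equation}
Indeed, subtract $Y_M(0)$, whose variation is at most $\V^r(Y^{(t)})$ for each $t$. On the block $M\le N<2M$, what remains has $\V^1$ norm $O(\int_0^2|Y_M(t)-Y_M(0)|\,dt)$. Its $\V^r$ norm over all $N$ is bounded by a constant times the $\ell^r$ norm in $M$ of these quantities, and Minkowski's inequality gives \eqref{interlace}.

Note that the interlaced sequence formed from $\psi^S_{i,M,t}$, $M\ge4S$, is $CS$-admissible, uniformly in $t\in[0,2]$. We apply the results of Section \ref{s5} to it on each line in the direction $e_i$.

\subsection{Proof of Proposition \ref{arith}}
Let $U=(2Q)^{C_1}$ with $C_1$ a large integer, and let $\chi(\xi)=\eta(U^{d+1}\xi)$. Using $\chi$ for every index, define
\[
\cD_Q:=\cB_{2Q}[\chi]-\cB_Q[\chi].
\]
We claim that its norm on $\prod_i\ell^{q_i}$ satisfies
\begin{equation}\label{DQ}
\|\cD_Q\|\les Q^{-c}.
\end{equation}
For $t\le1$, the kernel of $(e(P_i(Ut)\xi)-1)\chi(\xi)$ has $\ell^1$ norm $O(1/U)$. So Lemma \ref{approx} with $M=U$ and $\tau=1$, together with \eqref{Gsum}, shows that $\cB_Q[\chi]$ differs from $\Sigma^1_{U,w_Q}[\Pi_Q\chi]$ by an operator of norm $O(1/Q)$. The same holds with $2Q$ in place of $Q$. Up to such an error, $\cD_Q$ equals
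\[
\Sigma^1_{U,w_{2Q}-w_Q}[\Pi_{2Q}\chi]+\big(\Sigma^1_{U,w_Q}[\Pi_{2Q}\chi]-\Sigma^1_{U,w_Q}[\Pi_Q\chi]\big).
\]
All the multipliers here have norm $O(Q^\eps)$ by Theorem \ref{IW}. Theorem \ref{single}(b) applies to the first term. The second telescopes into terms containing the multiplier $\Pi_{2Q}\chi-\Pi_Q\chi$. Its support is at distance at least $1/(4Q^2)>Q/U$ from $\cR_Q$, so Theorem \ref{single}(a) applies. This proves \eqref{DQ}.

Let $M\ge Q^C$ with $C$ large. Then $\chi=1$ on the support of each $\psi^S_{i,M,t}$, and the translates of $\chi$ by $\cR_{2Q}$ have disjoint supports. Put $L_i=(\Pi_{2Q}\psi^S_{i,M,t})(D_i)$. It follows that
\[
Y_M(t):=(\cB_{2Q}-\cB_Q)[\psi^S_{i,M,t}]f=
\begin{cases}
\cD_Q(L_1f_1,\ldots,L_kf_k)&\text{in case A},\\
L_0\,\cD_Q(f_0,L_1f_1,\ldots,L_kf_k)&\text{in case B}.
\end{cases}
\]
Fix $t$ and take variations along the interlaced sequences. Proposition \ref{multi} with constant input gives $\|\V^\rho(L_if_i)\|_{q_i}\les Q^\eps$ for all $\rho>2$ and $\eps>0$. The kernel of $\cD_Q$ satisfies the hypothesis of Lemma \ref{local} with $H$ a fixed power of $Q$. By that lemma and \eqref{DQ}, the output of $\cD_Q$ has $\ell^q(\V^\rho)$ norm $O(Q^{\eps-c})$, again for all $\rho>2$ and $\eps>0$. In case B we apply Proposition \ref{multi} once more, to $L_0$ on $\ell^q$. In both cases $\|\V^r(Y^{(t)})\|_q\les Q^{-c/2}$, and \eqref{interlace} finishes the proof.\qed

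\subsection{Proof of Proposition \ref{cont}}
For fixed $\theta$, we have $\cT[\psi_i(\xi-\theta_i)]f=u\cdot\cT[\psi_i]\tilde f$, where $|u|=1$, $|\tilde f_i|=|f_i|$, and neither $u$ nor $\tilde f$ depends on the $\psi_i$. By \eqref{Gsum}, it suffices to prove both estimates, without the factor $Q^{2k+3}$, for
\[
\cW_N^S:=\frac1\tau\int_0^\tau\cT[\psi^S_{i,M,t}]\,dt.
\]
Lemma \ref{lep}(iii), \eqref{Vprop} and \eqref{interlace} give $\|\V^\rho(\cW_N^Sf)\|_q\les(\log S)^{k+1}$ for every $\rho>2$. This proves \eqref{cont1}. By \eqref{Vprop}, it also reduces \eqref{cont2} to a maximal estimate with a power gain in $S$.

Write $\eta(M^{d_i}\xi/(2S))=\phi^0_{i,M}+\phi^1_{i,M}+\phi^2_{i,M}$, where
\[
\phi^0_{i,M}(\xi)=\eta(M^{d_i}\xi),\qquad\phi^0_{i,M}(\xi)+\phi^1_{i,M}(\xi)=\eta(M^{d_i}\xi/S).
\]
Then $\tau(\cW_N^{2S}-\cW_N^S)f$ is the sum of the functions
\[
J_M^\tau:=\int_0^\tau\cT\big[e(P_i(Mt)\xi)\phi^{\sigma_i}_{i,M}\big]f\,dt
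\]
over those $\sigma\in\{0,1,2\}^I$ with $\sigma_j=2$ for some $j$. Fix such a $\sigma$. We must show that
\begin{equation}\label{goal}
\Big\|\sup_{M\ge S^C}\sup_{\tau\le2}|J_M^\tau|\Big\|_q\les S^{-c}.
\end{equation}
By Lemma \ref{lep}(ii), the left side is $O((\log S)^{k+1})$ for all exponents allowed in Theorem \ref{thmZ}. We call this the trivial bound.

Let $E=\{i\in[k]:\sigma_i\ne0\}$. Let $a_t$ be the product of the factors in $\cT$ with index in $[k]\setminus E$, multiplied by $f_0$ in case B. The kernel of $e(P_i(Mt)\xi)\phi^0_{i,M}$ and its $t$-derivative are $O(M^{-d_i}(1+|x|/M^{d_i})^{-2})$. Hence
\begin{equation}\label{at}
|a_t|+|\partial_ta_t|\les\prod_{i\in[k]\setminus E}\mathcal H_if_i,
\end{equation}
with an extra factor $|f_0|$ in case B. Here $\mathcal H_i$ is the Hardy--Littlewood maximal operator in the $i$th variable. Let $\tilde J_M^\tau(a)$ be the integral $J_M^\tau$ with $a_t$ replaced by a function $a$ independent of $t$. Writing $a_t=a_0+\int_0^t\partial_ua_u\,du$ gives
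\begin{equation}\label{parts}
\sup_\tau|J_M^\tau|\le\sup_\tau|\tilde J_M^\tau(a_0)|+2\int_0^2\sup_\tau|\tilde J_M^\tau(\partial_ua_u)|\,du.
\end{equation}

Suppose that $E\ne\emptyset$. For $i\in E$ we may replace $f_i$ by
\[
g_{i,M}:=\big(\eta(M^{d_i}D_i/(4S))-\eta(2M^{d_i}D_i)\big)f_i,
\]
since this multiplier equals one on the support of $\phi^{\sigma_i}_{i,M}$. Interpolation between $p=2$ and $p=\infty$ gives
\begin{equation}\label{LP}
\sum_M\|g_{i,M}\|_p^p\les\log S\,\|f_i\|_p^p\qquad(2\le p<\infty).
\end{equation}
Consider the subfamily of polynomials indexed by $E$ in case A, and by $E\cup\{0\}$ in case B. By Lemma \ref{approx} with $Q=1$, the operator $\tilde J_M^\tau$ differs from the operator $\Sigma^\tau_{M,1}[\phi^{\sigma_i}_{i,M}]$ of this subfamily by $O(S/M)$, with the supremum in $\tau$ inside the norm. Here $a=1$ in case A, and $a$ takes the place of $f_0$ in case B. For $M\ge S^C$, the multiplier $\phi^2_{j,M}$ vanishes within distance $SM^{-d_j}/2$ of $\cR_S$. Theorem \ref{single}(a), with $Q=S$, therefore shows that
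\begin{equation}\label{Jgain}
\text{the operator }\sup_\tau|\tilde J_M^\tau|\text{ has norm }O(S^{-c})
\end{equation}
for any fixed exponents allowed in Section \ref{s3}. We now distinguish three cases.

\smallskip\noindent\textbf{Case A.}
Here $E\ne\emptyset$ and $\tilde J_M^\tau(a)=a\tilde J_M^\tau(1)$. By \eqref{at}, \eqref{parts} and H\"older's inequality, we may discard the indices outside $E$ and assume $E=[k]$. Take every $q_i$ equal to $\max(2,k)$, and bound the supremum over $M$ by the $\ell^q$ sum. Then \eqref{Jgain}, H\"older's inequality and \eqref{LP} give \eqref{goal}. Any other allowed tuple $(1/q_i)$ lies strictly between this tuple and a third allowed one. So interpolation with the trivial bound proves \eqref{goal} in general.

\smallskip\noindent\textbf{Case B with $E\ne\emptyset$.}
Take $q_i=2\#E$ for $i\in E$, and $q_i=\infty$ for the other indices, including $i=0$. Then $q=2$. By \eqref{at}, \eqref{parts} and \eqref{Jgain},
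\[
\big\|\sup_\tau|J_M^\tau|\big\|_2\les S^{-c}\prod_{i\in E}\|g_{i,M}\|_{2\#E}.
\]
Summing the squares with \eqref{LP} gives \eqref{goal} for these exponents. The set of exponents in Theorem \ref{thmB} is open, so interpolation with the trivial bound gives \eqref{goal} throughout that set.

\smallskip\noindent\textbf{Case B with $E=\emptyset$.}
Now $\sigma_0=2$, and $\tilde J_M^\tau$ is the linear multiplier with symbol
\[
\phi^2_{0,M}(\xi)\int_0^\tau e(P_0(Mt)\xi)\,dt.
\]
Let $\varrho$ be the density of the image of $\ind{[0,\tau]}\,dt$ under $t\mapsto M^{-d_0}P_0(Mt)$. This polynomial has a nonzero integer leading coefficient, so $\varrho$ gives mass $O(h^{1/d_0})$ to each interval of length $h$. Splitting $[0,\tau]$ at the sign changes of the first two derivatives, we write $\varrho$ as a sum of $O(1)$ nonnegative functions, each monotone on an interval and zero outside it. It follows that $\|\varrho(\cdot+h)-\varrho\|_1\les|h|^{1/d_0}$.

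After rescaling by $M^{d_0}$, the kernel of our multiplier on $\R$ is a reflection of the convolution of $\varrho$ with a Schwartz bump of width $1/S$ and mean zero. Its $L^1$ norm is therefore $O(S^{-1/d_0})$. By sampling, $\tilde J_M^\tau$ has norm $O(S^{-1/d_0})$ on $\ell^\infty$. With \eqref{at} and \eqref{parts}, this gives \eqref{goal} when all exponents are infinite, and we interpolate with the trivial bound as before.

\smallskip
This proves Proposition \ref{cont}, and with it Theorems \ref{thmZ}, \ref{thmA} and \ref{thmB}.\qed

\end{document}
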